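\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\del}{\partial}
\newcommand{\Harm}{\operatorname{Harm}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\O}{\mathcal{O}}

\begin{document}

\begin{frontmatter}
\title{A Hodge theorem for $\Z_2$-harmonic 1-forms by changing the metric near the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a codimension two submanifold of a closed manifold of dimension at least three, and fix a double cover branched along $\Sigma$. We show that any metric can be changed in an arbitrarily small neighbourhood of $\Sigma$ so that every anti-invariant class of degree one is represented by a bounded $\Z_2$-harmonic 1-form with singular set $\Sigma$. One metric works for all classes at once. Any given non-zero class can also be made nondegenerate, unless the normal bundle forbids this, which never happens in dimension three. In particular, a link in a homology 3-sphere is the singular set of a non-zero $\Z_2$-harmonic 1-form for some metric if and only if its determinant vanishes.
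\end{abstract}
\end{frontmatter}

\section{Introduction}
Throughout this paper $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge3$ and $\Sigma\subset M$ is a non-empty closed smooth submanifold of codimension two. We fix a flat real Euclidean line bundle $\I$ over $M\setminus\Sigma$ with monodromy $-1$ around every meridian of $\Sigma$. Nothing is assumed to be orientable. Let $\hat M$ be the double cover of $M\setminus\Sigma$ on which $\I$ becomes trivial, and let $H^1_-(\hat M)=H^1(M\setminus\Sigma;\I)$ be the anti-invariant part of its real cohomology.

By the Hodge theory of Hunsicker and Mazzeo \cite{HM}, each class in $H^1_-(\hat M)$ contains exactly one $\I$-valued 1-form that is closed, coclosed and square integrable. We call it the \emph{harmonic representative}. The forms that occur in gauge theory, starting with the work of Taubes \cite{Taubes}, are also bounded, and we reserve the name \emph{$\Z_2$-harmonic 1-form} for these. As in \cite{Salm}, we call $\Sigma$ the singular set. The form may have ordinary zeros elsewhere.

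Boundedness is a strong condition. In a normal complex coordinate $z$, a harmonic representative has leading term $\operatorname{Re}\d(Az^{1/2})$ near $\Sigma$, see Donaldson \cite{Donaldson}. It is bounded exactly when $A$ vanishes along all of $\Sigma$, which amounts to infinitely many equations. In that case the next term is $\operatorname{Re}\d(Bz^{3/2})$, and the form is called \emph{nondegenerate} if $B$ has no zeros. Here $B$ is a section of a rank two bundle $E_{3/2}\to\Sigma$, defined in Section \ref{sec:model}. It equals $N^{-3/2}$ if the normal bundle $N$ is oriented.

A non-zero $\Z_2$-harmonic 1-form can only exist if $H^1_-(\hat M)\ne0$. For links in homology spheres this is the condition on the Alexander polynomial found by Haydys \cite{Haydys}. In the other direction, Salm \cite{Salm} proved existence for a suitable metric when $n=3$ and $\dim H^1_-(\hat M)\ge 2p+1$, where $p$ is the number of components of $\Sigma$. His proof stretches necks around $\Sigma$ and uses the Nash--Moser theorem. It gives one form for each metric, whose class is prescribed modulo a subspace of dimension $2p$.

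Other existence results concern special configurations. He \cite{He} used a $\Z_3$-symmetry, and He and Parker \cite{HP} and Yan \cite{Yan} used gluing. Chen, He and Yan \cite{CHY} developed a surgery based on Calabi's theory of intrinsically harmonic forms \cite{Calabi}. Chen, He and Salm \cite{CHS} realized every compact codimension two submanifold of $\R^n$ with trivial normal bundle, and inserted such singular sets into small balls of closed manifolds that already carry a harmonic form. Chen and He \cite{CH} realized any pair of knots lying in disjoint balls of a closed oriented 3-manifold, and so found the first examples on $S^3$. Finally, He and Salm \cite{HS} showed that certain degenerate $\Z_2$-harmonic 1-forms become nondegenerate after a perturbation of the metric.

We show that the necessary condition is sufficient, in every dimension and for every class. Moreover, a single metric realizes all classes.

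\begin{theorem}\label{thm:main}
Let $U$ be any neighbourhood of $\Sigma$.
\begin{enumerate}
\item There is a smooth metric $g'$ on $M$, equal to $g$ outside $U$, for which the harmonic representative of every class in $H^1_-(\hat M)$ is a $\Z_2$-harmonic 1-form with singular set $\Sigma$.
\item Suppose that $E_{3/2}$ has $d\in\{1,2\}$ pointwise linearly independent sections, and let $L\colon H^1_-(\hat M)\to\R^d$ be linear. Then $g'$ can be chosen such that, in addition, the representative of $\sigma$ is nondegenerate if and only if $L(\sigma)\neq0$.
\end{enumerate}
For $n=3$ the hypothesis of part 2 always holds with $d=1$, and it holds with $d=2$ if $M$ is orientable.
\end{theorem}

The theorem is sharp in several respects. The space of $\Z_2$-harmonic 1-forms always injects into $H^1_-(\hat M)$, so it cannot be larger. A nondegenerate form gives a section of $E_{3/2}$ without zeros, so part 2 needs its hypothesis. The forms whose $B$-term vanishes at a given point make up a subspace of codimension at most two, so $d$ cannot be increased. Finally, the theorem fails for $n=2$. If $\Sigma$ consists of four points in $S^2$, then the harmonic representatives lift to harmonic forms on a torus, and every non-zero one is unbounded on $S^2$.

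\begin{corollary}\label{cor:iff}
The pair $(\Sigma,\I)$ carries a non-zero $\Z_2$-harmonic 1-form for some metric on $M$ if and only if $H^1_-(\hat M)\ne0$. It carries a nondegenerate one for some metric if and only if, in addition, $E_{3/2}$ has a section without zeros.
\end{corollary}

In dimension three we get the converse of the result of Haydys. We also see that one summand $S^1\times S^2$ is enough for the stabilization in \cite{Salm}.

\begin{corollary}\label{cor:links}
\begin{enumerate}
\item A link in an integral homology 3-sphere is the singular set of a non-zero $\Z_2$-harmonic 1-form for some metric if and only if its Alexander polynomial vanishes at $-1$. The form can then be taken nondegenerate.
\item For $n=3$ and any $(M,\Sigma,\I)$, the link $\Sigma$ is the singular set of a nondegenerate $\Z_2$-harmonic 1-form for some metric on $M\#(S^1\times S^2)$.
\end{enumerate}
\end{corollary}

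All of this follows from Theorem \ref{thm:expansion}, which prescribes the expansions of all harmonic representatives along $\Sigma$ up to any finite order. The same theorem gives the following.

\begin{corollary}\label{cor:subspace}
For every linear subspace of $H^1_-(\hat M)$ there is a metric, equal to $g$ outside $U$, for which this subspace consists of exactly the classes with a bounded harmonic representative.
\end{corollary}

\begin{remark}
For $n=3$, the metrics in \cite{Salm} contain a flat cylinder of length $s$. Ours can be made to do so for any $s>0$: first insert the cylinder into $g$ inside $U\setminus\Sigma$, and then apply Theorem \ref{thm:main} with a smaller $U$. We do not claim that $g'$ depends continuously on $s$, or that it is close to $g$ inside $U$.
\end{remark}

The proof does not move $\Sigma$ and does not use the Nash--Moser theorem. It rests on two observations.
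\begin{enumerate}
\item If the metric is rotationally symmetric around $\Sigma$, then $A$ is determined by the lowest Fourier mode in the meridian direction. Suppose that each form in a basis carries its own high Fourier mode. Then the low modes of all these forms can be corrected independently, by solving a linear algebra problem on each meridian in a shell around $\Sigma$. This turns an approximate solution into an exact one (Section \ref{sec:fixed}).
\item If a tube around $\Sigma$ conducts much better than its exterior, then the forms in the tube are determined by the fluxes arriving from outside. We rearrange these fluxes by a diffeomorphism of the boundary. Moving a piece of flux around a meridian reverses its sign, so any configuration can be approximated up to scale. This gives the approximate solution (Section \ref{sec:flux}).
\end{enumerate}

Several ingredients are borrowed. The rotationally symmetric model near $\Sigma$ is taken from \cite{Salm}. Solving algebraically for the metric in terms of a flux goes back to Calabi \cite{Calabi} and is used for a single $\Z_2$-harmonic form in \cite{CH,CHY,HS}. In particular, He and Salm \cite{HS} use such a correction in a shell at the linearized level, and a remark in \cite{CHS} suggests that surgery with cylindrical models could replace the Nash--Moser theorem. Steering solutions with high-contrast coefficients is familiar from the conductivity equation, see \cite{ABD,CS}. Our smoothness argument is modelled on G\"unther's approach to isometric embeddings \cite{Gunther}.

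\section{The model metric}\label{sec:model}
Choose a metric $g_\Sigma$ on $\Sigma$, and a Euclidean structure with a compatible connection on the normal bundle $N$. They define a smooth metric on the total space of $N$. In local polar coordinates, with connection form $\mathfrak a$, it reads
$$
g_N=\d r^2+r^2(\d\phi+\mathfrak a)^2+g_\Sigma .
$$
For $n=3$ this metric is flat. We identify a neighbourhood of the zero section with a tubular neighbourhood of $\Sigma$ inside $U$, and write $V_R=\{r\le R\}$. On these tubes all norms, operators and integrals refer to $g_N$, unless another metric is named. A \emph{circle} is a circle $r=\text{const}>0$ in a fibre of $N$.

\subsection{Fourier modes}
Over a small open subset of $\Sigma$, orient $N$ and let $\tau_t$ be the rotation by the angle $t$. It is an isometry, and it acts on $\I$-valued forms using parallel transport in $\I$. The monodromy condition says that $\tau_{2\pi}^*=-1$. Hence the Lie derivative $\del_\phi$ is invertible on $\I$-valued forms, with inverse $-\frac12\int_0^{2\pi}\tau_t^*\,\d t$. We say that a form has \emph{order} $\ell\in\{\frac12,\frac32,\dots\}$ if $\del_\phi^2$ acts on it as $-\ell^2$. This does not depend on the orientation.

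Fix $K\in\{\frac12,\frac32,\dots\}$ and let
$$
\Pi=\frac1\pi\sum_{\ell\le K}\int_0^{2\pi}\cos(\ell t)\,\tau_t^*\,\d t
$$
be the projection onto the orders $\ell\le K$. It is globally defined on the tube, acts on each circle separately as an orthogonal projection, and commutes with $\d$ and $\d^*$.

Let $E_\ell\to\Sigma$ be the rank two bundle whose fibre at $x$ consists of the sections of $\I$ of order $\ell$ over the unit circle in $N_x$. Up to isomorphism it is independent of our choices. If $N$ is oriented, then its elements are the functions $\operatorname{Re}(Be^{i\ell\phi})$, and $E_\ell$ is orientable. We regard sections of $E_\ell$ as sections of $\I$ that are independent of $r$. Horizontal differentiation defines a connection $\nabla$ on $E_\ell$, and on sections of order $\ell$
$$
\Delta=-\del_r^2-r^{-1}\del_r+\ell^2r^{-2}+\nabla^*\nabla .
$$
So if $\beta\in\Gamma(E_\ell)$ satisfies $\nabla^*\nabla\beta=\lambda\beta$, then
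$$
h[\beta]:=I_{\ell\lambda}(r)\,\beta,\qquad
I_{\ell\lambda}(r)=r^\ell\sum_{i\ge0}\frac{(\lambda r^2/4)^i}{i!\,(\ell+1)\cdots(\ell+i)},
$$
is harmonic. We call a section of $E_\ell$ \emph{finite} if it is a finite sum of eigensections, and extend $h[\,\cdot\,]$ linearly. Finite sections are dense in the $C^1$ topology, and for each of them
\begin{equation}\label{eq:leading}
r^{-\ell}h[\beta]=\beta+\O(r^2)\quad\text{in }C^1(\Sigma;E_\ell).
\end{equation}
Let $\mathcal P_K$ be the span of the $h[\beta]$ of order at most $K$.

Let $\cH(V_R)$ be the space of sections $f$ of $\I$ over $V_R\setminus\Sigma$ that are locally $W^{1,2}$ and have $\|f\|_{V_R}:=\|\d f\|_{L^2(V_R)}<\infty$. Define $\cH=\cH(M)$ in the same way. All orders are at least $\frac12$, so
\begin{equation}\label{eq:hardy}
\int_{V_R}r^{-2}|f|^2\le4\int_{V_R}|\d f|^2 .
\end{equation}
Together with the Poincar\'e inequality on the exterior of the tube, this shows that $\cH(V_R)$ and $\cH$ are Hilbert spaces. Cutting off in $r$, it also shows that smooth sections vanishing near $\Sigma$ are dense in both.

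\begin{lemma}\label{lem:decay}
If $u\in\cH(V_R)$ is harmonic, then $v=u-\Pi u$ satisfies $|v|+r|\d v|=\O(r^{K+1})$.
\end{lemma}
\begin{proof}
Expand $u$ in an orthonormal basis of eigensections $\beta$ of the bundles $E_\ell$. Each coefficient solves a Bessel equation in $r$, and \eqref{eq:hardy} excludes the solution that grows like $r^{-\ell}$. With $R'=R/2$ we get
$$
v=\sum_{\beta:\ \ell\ge K+1}c_\beta\,\frac{I_{\ell\lambda}(r)}{I_{\ell\lambda}(R')}\,\beta .
$$
The $\beta$ are eigensections of an elliptic operator on the unit circle bundle, with eigenvalues $\ell^2+\lambda$. So their number and their $C^1$ norms grow polynomially in $\ell^2+\lambda$. The $c_\beta$ decay faster than any power, because $u$ is smooth at $r=R'$. For $r\le R'$ the power series gives $I_{\ell\lambda}(r)\le(r/R')^\ell I_{\ell\lambda}(R')$ and $0\le rI_{\ell\lambda}'\le(\ell+\lambda r^2)I_{\ell\lambda}$. Summing these bounds proves the lemma.
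\end{proof}

\subsection{Conductivities}
A \emph{conductivity} is a positive definite symmetric bilinear form on $T^*M$ with values in densities. A metric $g$ has the conductivity $a_g^{ij}=\sqrt{\det g}\,g^{ij}$, and we write $a_N$ for that of $g_N$. Since $n\ge3$, every smooth conductivity comes from a unique metric, namely $g_{ij}=(\det a)^{1/(n-2)}(a^{-1})_{ij}$. Constant multiples of $a$ correspond to constant multiples of $g$.

By Cartan's formula, a closed $\I$-valued 1-form $\alpha$ equals $\d(\del_\phi^{-1}\iota_{\del_\phi}\alpha)$ on the tube. So every $\sigma\in H^1_-(\hat M)$ has a smooth representative $\alpha$ that vanishes on a neighbourhood of a given $V_R$. Let $a$ be a measurable conductivity that is bounded above and below. By the Riesz theorem there is a unique form $\omega_a(\sigma)\in\alpha+\d\cH$ with
\begin{equation}\label{eq:weak}
\int_M a(\omega_a(\sigma),\d f)=0\qquad\text{for all }f\in\cH .
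\end{equation}
It does not change when $a$ is multiplied by a constant. If $a$ is smooth, then $\omega_a(\sigma)$ is the harmonic representative for the corresponding metric.

\subsection{Prescribing the expansion}
We can now state the result from which the others follow.

\begin{theorem}\label{thm:expansion}
Let $P\colon H^1_-(\hat M)\to\mathcal P_K$ be any linear map. There are a constant $c>0$ and a smooth metric $g'$, equal to $g$ outside $U$ and to a constant multiple of $g_N$ near $\Sigma$, with the following property. For every $\sigma$, the $g'$-harmonic representative of $\sigma$ is given near $\Sigma$ by
$$
c\,\d\big(P(\sigma)+v_\sigma\big),\qquad |v_\sigma|+r|\d v_\sigma|=\O(r^{K+1}).
$$
\end{theorem}

For the proof, fix a basis $\sigma_1,\dots,\sigma_b$ of $H^1_-(\hat M)$, where we may assume $b\ge1$. Set
$$
k_j=K+j\,(K+\tfrac12)\in\Z+\tfrac12 .
$$
Choose a finite section $\beta_j$ of $E_{k_j}$ such that $\beta_j$ and $\nabla\beta_j$ have no common zero. This is possible because the condition is $C^1$-open and holds for any section transverse to the zero section. Our target functions are
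$$
h_j=P(\sigma_j)+h[\beta_j],\qquad\text{so that}\quad\Pi h_j=P(\sigma_j).
$$
By \eqref{eq:leading} we can fix $\rho>0$ such that $V_{5\rho}\subset U$ and
\begin{equation}\label{eq:marker}
\d h[\beta_j]\text{ does not vanish identically along any circle in }V_{4\rho}.
\end{equation}
Indeed, the $\phi$-derivative of $h[\beta_j]$ detects $\beta_j$, and its horizontal derivative detects $\nabla\beta_j$. We use the regions
$$
S=\{\rho\le r\le2\rho\},\quad V'=V_{3\rho},\quad V=V_{4\rho},\quad Y=\del V,\quad W=\overline{M\setminus V}.
$$

\section{The fixed point argument}\label{sec:fixed}
In this section we work in $V$ only. We show that a small harmonic error in $h_1,\dots,h_b$ can be removed from the orders $\ell\le K$ by changing the conductivity in the shell $S$.

Fix an integer $m>n/2$ and write $\|\cdot\|_m$ for the $W^{m,2}$ norm. Let $\cF$ be the space of $\I$-valued 1-forms of class $W^{m,2}$ on $M\setminus\Sigma$ that are supported in $S$. Let $\Harm\subset\cH(V')$ be the closed subspace of harmonic sections. The norm of a tuple is the largest norm of its entries. For a square integrable $\I$-valued 1-form $F$ on $V$, define $GF\in\cH(V)$ by the Neumann problem
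$$
\int_V\langle\d GF,\d f\rangle=\int_V\langle F,\d f\rangle\qquad\text{for all }f\in\cH(V).
$$
The operator $G$ commutes with $\Pi$.

\subsection{Two linear operators}
The first lemma is the reason for adding the terms $h[\beta_j]$.

\begin{lemma}\label{lem:J}
There is a linear operator $J$ that sends $b$-tuples $F=(F_j)$ of $\I$-valued 1-forms on $V\setminus\Sigma$ to fields of symmetric endomorphisms of $T^*M$, such that
$$
\Pi\big((JF)\,\d h_j\big)=\Pi F_j\qquad(1\le j\le b).
$$
It is given by integration along the circles against a smooth kernel.
\end{lemma}
\begin{proof}
For a circle $C$, let $Z_C$ be the space of $b$-tuples $y=(y_j)$ of sections of $T^*M\otimes\I$ along $C$ with $\Pi y_j=y_j$. These spaces form a smooth vector bundle of finite rank over the space of circles. With $\odot$ denoting the symmetric product, set
$$
\mathsf s(y)=\sum_j\d h_j\odot y_j,\qquad (\mathcal My)_j=\Pi\big(\mathsf s(y)\,\d h_j\big).
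$$
Since $\I\otimes\I$ is trivial, $\mathsf s(y)$ is an ordinary symmetric endomorphism. The map $\mathcal M$ is a smooth endomorphism of the bundle $Z$, and
$$
\sum_j\int_C\langle(\mathcal My)_j,y_j\rangle=\sum_j\int_C\langle\mathsf s(y)\,\d h_j,y_j\rangle=\int_C|\mathsf s(y)|^2 .
$$
So if $\mathsf s$ is injective on each $Z_C$, then $\mathcal M$ is invertible and we can take $J=\mathsf s\,\mathcal M^{-1}\Pi$.

Use a rotation invariant coframe along $C$ and a parallel frame of $\I$. Then
$$
y_j=\sum_{|\ell|\le K}y_{j\ell}\,e^{i\ell\phi},\qquad
\d h_j=w_je^{ik_j\phi}+\bar w_je^{-ik_j\phi}+\sum_{|\ell|\le K}p_{j\ell}\,e^{i\ell\phi},
$$
with $\ell\in\Z+\frac12$ and coefficients in $\C^n$. By \eqref{eq:marker}, $w_j\ne0$. Suppose $y\ne0$. Take the largest $j$ with $y_j\ne0$, and then the largest $\ell$ with $y_{j\ell}\neq0$. As $y_j$ is real, $\ell\ge\frac12$. The terms of $\mathsf s(y)$ with index $j'<j$ have frequencies at most $k_{j'}+K<k_j+\ell$. Hence the coefficient of $e^{i(k_j+\ell)\phi}$ in $\mathsf s(y)$ is $w_j\odot y_{j\ell}$. A symmetric product of two non-zero complex vectors is non-zero, so $\mathsf s(y)\ne0$.
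\end{proof}

Fix a cutoff function $\chi(r)$ that equals $1$ near $[0,\rho]$ and $0$ near $[2\rho,\infty)$.

\begin{lemma}\label{lem:X}
There is a linear map $X\colon\Harm\to\cF$, bounded with respect to every Sobolev norm on the target, such that $\Pi Xe=Xe$ and $GXe=\chi\,\Pi e$.
\end{lemma}
\begin{proof}
Since $\Pi e$ is harmonic, $p=\Delta(\chi\Pi e)$ is smooth and supported in $S$. Interior elliptic estimates bound all its derivatives by $\|e\|_{V'}$. Put $Xe=-(\del_\phi^{-1}p)\,\del_\phi^\flat$, where $\del_\phi^\flat$ is the 1-form dual to the rotation field. This does not depend on the local orientation of $N$, and $\Pi Xe=Xe$. The rotation field is divergence free, so $\d^*Xe=p$. Thus, for every smooth $f$ on $V$ that vanishes near $\Sigma$,
$$
\int_V\langle Xe,\d f\rangle=\int_Vpf=\int_V\langle\d(\chi\Pi e),\d f\rangle .
$$
Such $f$ are dense in $\cH(V)$.
\end{proof}

\subsection{The local problem}
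\begin{proposition}\label{prop:local}
There are $\eta_0,C_0>0$ with the following property. To each $e\in\Harm^b$ with $\|e\|_{V'}\le\eta_0$ one can assign a tuple $F(e)\in\cF^b$ and a smooth field $q$ of symmetric endomorphisms, supported in $S$ and with $|q|\le\frac12$, such that
\begin{enumerate}
\item $F(0)=0$ and $\|F(e)-F(e')\|_m\le C_0\|e-e'\|_{V'}$, and
\item the sections $u_j=h_j+e_j-GF_j(e)$ on $V'$ satisfy $F_j(e)=q\,\d u_j$, and $\Pi u_j=\Pi h_j$ on $V_\rho$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: a quadratic equation.} Let $S'=\{\rho/2<r<5\rho/2\}$. For $\theta\in\cF^b$ and $e\in\Harm^b$ define
\begin{equation}\label{eq:linear}
q=J(Xe-\theta),\qquad F_j=q\,\d h_j+\theta_j,\qquad\zeta_j=\d(e_j-GF_j)|_{S'} .
\end{equation}
These depend linearly on $(\theta,e)$, and $q$ and $F$ are supported in $S$. By Lemmas \ref{lem:J} and \ref{lem:X},
$$
\Pi F_j=\Pi(Xe_j-\theta_j)+\Pi\theta_j=Xe_j .
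$$
Hence $u_j=h_j+e_j-GF_j$ satisfies
$$
\Pi u_j=\Pi h_j+\Pi e_j-GXe_j=\Pi h_j+(1-\chi)\Pi e_j ,
$$
which equals $\Pi h_j$ on $V_\rho$ for every choice of $\theta$. Since $\d u_j=\d h_j+\zeta_j$ on $S'$, the remaining condition $F_j=q\,\d u_j$ is equivalent to
\begin{equation}\label{eq:quadratic}
\theta=Q(\theta,e):=(q\,\zeta_j)_{j}.
\end{equation}

\textit{Step 2: solving it.} We have $\Delta GF_j=\d^*F_j$ in the interior of $V\setminus\Sigma$. Interior elliptic estimates give
\begin{equation}\label{eq:base}
\|q\|_m+\|F\|_m+\|\zeta\|_m\le C(\|\theta\|_m+\|e\|_{V'}),
\end{equation}
where the norm of $\zeta$ is taken over $S'$. As $W^{m,2}$ is an algebra, $Q$ is a bounded homogeneous quadratic map from $\cF^b\times\Harm^b$ to $\cF^b$. So for small $\eta_0$, on the set where $\|\theta\|_m\le\eta_0$ and $\|e\|_{V'}\le\eta_0$, it satisfies $\|Q\|_m\le\eta_0$ and is $\frac12$-Lipschitz in each variable. The contraction principle gives a solution $\theta(e)$ of \eqref{eq:quadratic}, which is Lipschitz in $e$ and has $\theta(0)=0$. By \eqref{eq:base} this proves part 1. It also gives $|q|\le\frac12$ if $\eta_0$ is small enough.

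\textit{Step 3: smoothness.} The solution is the limit of the smooth iterates $\theta^0=0$, $\theta^{i+1}=Q(\theta^i,e)$. We show that they are bounded in every Sobolev norm.

Choose finitely many vector fields on $V\setminus\Sigma$ that span every tangent space and descend to the space of circles. Let $D$ range over the compositions of $k$ covariant derivatives along these fields, and put $|\theta|_k=\max_D\|D\theta\|_m$. Then $\|\theta\|_{m+k}$ is equivalent to $\|\theta\|_{m+k-1}+|\theta|_k$.

Three operators act on $\theta$ in \eqref{eq:linear}: the operator $J$, multiplication by $\d h_j$, and $F\mapsto\d GF|_{S'}$. The commutator of $D$ with each of them is bounded from $W^{m+k-1,2}$ to $W^{m,2}$, on tensors supported in $S$. For $J$, integration by parts in $\phi$ shows that its commutator with one of our derivatives is again an integral along the circles with a smooth kernel. For multiplication it is the Leibniz rule. The third operator is pseudodifferential of order zero up to a smoothing operator, and $D$ has scalar principal symbol, so their commutator has order $k-1$. Moving $D$ past these operators and using their $W^{m,2}$ bounds, we find
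$$
|q|_k+|\zeta|_k\le C|\theta|_k+C_k\big(\|\theta\|_{m+k-1}+\|e\|_{V'}\big),
$$
where $C$ \emph{does not depend on $k$}. The Leibniz rule gives, again with $C$ independent of $k$,
$$
|Q(\theta,e)|_k\le C\big(|q|_k\|\zeta\|_m+\|q\|_m|\zeta|_k\big)+C_k\|q\|_{m+k-1}\|\zeta\|_{m+k-1}.
$$
Combining these with \eqref{eq:base},
$$
|\theta^{i+1}|_k\le C\eta_0\,|\theta^i|_k+C_k\big(1+\|\theta^i\|_{m+k-1}\big)^2 .
$$
Decrease $\eta_0$ once, so that $C\eta_0\le\frac12$. By induction on $k$, the iterates are bounded in $W^{m+k,2}$ for all $k$. Hence $\theta(e)$ and $q$ are smooth.
\end{proof}

\section{The boundary fluxes}\label{sec:flux}
To apply Proposition \ref{prop:local} we need a metric for which the harmonic representatives of the $\sigma_j$ are close to a common multiple of the $\d h_j$ on $V'$. We construct it by changing the metric outside $V$. Afterwards we prove the results of the introduction.

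\subsection{Rearranging fluxes}
An isotopy that starts at the identity lifts to $\I$ by parallel transport. In this way its final map $\psi$ acts on $\I$-valued densities by push-forward, and it preserves their $L^1$ norm.

\begin{lemma}\label{lem:rearrange}
Let $Y_0$ be a component of $Y$. Let $\nu_1,\dots,\nu_b$ and $\mu_1,\dots,\mu_b$ be smooth $\I$-valued densities on $Y_0$, and suppose that the $\nu_j$ are linearly independent. Then there is a $\delta_0>0$ with the following property. For every $\delta\in(0,\delta_0]$, every $\gamma>0$ and every finite family of continuous sections $f_i$ of $\I$ over $Y_0$, there is an isotopy of $Y_0$ whose final map $\psi$ satisfies
$$
\Big|\int_{Y_0}(\psi_*\nu_j-\delta\mu_j)f_i\Big|<\gamma\qquad\text{for all }i,j .
$$
\end{lemma}
\begin{proof}
The double cover $\hat Y_0$ defined by $\I$ is connected and has dimension $n-1\ge2$. Sections of $\I$ are odd functions on it. Fix a measurable section $s\colon Y_0\to\hat Y_0$ and use it to view the $\nu_j$ as signed measures. By linear independence,
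$$
\kappa=\min_{t\in\R^b,\ |t|=1}\Big\|\sum_jt_j\nu_j\Big\|_{L^1}>0 .
$$
Set $\delta_0=\kappa/(1+\sum_j\|\mu_j\|_{L^1})$. For a measurable map $\Phi\colon Y_0\to\hat Y_0$ with finitely many values, define the matrix
$$
\Lambda(\Phi)_{ij}=\int_{Y_0}(f_i\circ\Phi)\,\nu_j ,
$$
and let $\mathcal S$ be the set of these matrices.

\textit{Step 1: $\mathcal S$ is convex.} We use Lyapunov's theorem, which says that a finite non-atomic measure with values in a finite dimensional space has convex range \cite[Theorem 5.5]{Rudin}. Given $\Phi_0,\Phi_1$ and $t\in[0,1]$, it provides a set $\Omega$ with
$$
\int_\Omega(f_i\circ\Phi_1-f_i\circ\Phi_0)\,\nu_j=t\big(\Lambda(\Phi_1)-\Lambda(\Phi_0)\big)_{ij}\qquad\text{for all }i,j.
$$
The map that equals $\Phi_1$ on $\Omega$ and $\Phi_0$ elsewhere has matrix $(1-t)\Lambda(\Phi_0)+t\Lambda(\Phi_1)$.

\textit{Step 2: the matrix $(\delta\int\mu_jf_i)$ lies in the closure of $\mathcal S$.} Take any real numbers $c_{ij}$, and define $\varphi\colon\hat Y_0\to\R^b$ by $\varphi_j=\sum_ic_{ij}f_i$. Let $|\varphi|$ attain its maximum at $x$. Let $\Phi$ equal $x$ where $\sum_j\varphi_j(x)\nu_j\ge0$, and the image of $x$ under the deck transformation elsewhere. As $\varphi$ is odd,
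$$
\sum_{i,j}c_{ij}\Lambda(\Phi)_{ij}=\Big\|\sum_j\varphi_j(x)\nu_j\Big\|_{L^1}\ge\kappa\max|\varphi|\ge\sum_{i,j}c_{ij}\,\delta\!\int_{Y_0}\mu_jf_i .
$$
So no hyperplane strictly separates our matrix from the convex set $\overline{\mathcal S}$.

\textit{Step 3: each $\Lambda(\Phi)$ is approximated by isotopies.} By the Vitali covering theorem and the Lebesgue density theorem, there are finitely many disjoint closed balls $D_k\subset Y_0$, continuous lifts $s_k\colon D_k\to\hat Y_0$ and points $x_k\in\hat Y_0$ as follows. Outside a set of arbitrarily small measure, every $y\in Y_0$ lies in some $D_k$ and has $s(y)=s_k(y)$ and $\Phi(y)=x_k$.

Move the $x_k$ slightly, so that their images in $Y_0$ differ from each other and from the centres of the balls. Removing finitely many points does not disconnect $\hat Y_0$. So we can move the lifted centre of $D_k$ to $x_k$, for one $k$ after another, by isotopies of $Y_0$ that fix the other centres. Precede these by an isotopy that shrinks each $D_k$ towards its centre. The lift $\hat\psi$ of the final map then sends each $s_k(D_k)$ into an arbitrarily small neighbourhood of $x_k$. Since the $f_i$ are bounded and continuous,
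$$
\int_{Y_0}(\psi_*\nu_j)f_i=\int_{Y_0}(f_i\circ\hat\psi\circ s)\,\nu_j
$$
is as close to $\Lambda(\Phi)_{ij}$ as we like.
\end{proof}

\subsection{Variation of the exterior metric}
For a conductivity $a$ and a square integrable $\I$-valued 1-form $F$ on $V$, define $G_aF\in\cH$ by
$$
\int_Ma(\d G_aF,\d f)=\int_V\langle F,\d f\rangle\qquad\text{for all }f\in\cH .
$$

\begin{proposition}\label{prop:steer}
For every $\eta>0$ there are a smooth conductivity $a$ on $M$ and constants $\epsilon,c>0$ such that
\begin{enumerate}
\item $a=a_N$ on $V$ and $a=\epsilon a_g$ outside $U$,
\item $\omega_a(\sigma_j)=c\,\d u_j^0$ on $V$, where $u_j^0\in\cH(V)$ and $\|u^0_j-h_j\|_{V'}\le\eta$, and
\item $\|G_aF-GF\|_{V'}\le\eta\|F\|_m$ for all $F\in\cF$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: the exterior fluxes.} Represent $\sigma_j$ by a form $\alpha_j$ that vanishes near $V$. Solve the Dirichlet problem on $(W,g)$ to find $w_j$ with $w_j|_Y=0$ such that $\xi_j=\alpha_j+\d w_j$ is coclosed. It is smooth up to the boundary. Extending $w_j$ and $\xi_j$ by zero over $V$, we have $\xi_j\in\alpha_j+\d\cH$. By Green's formula, the normal component of $\xi_j$ defines a smooth $\I$-valued density $\nu_j$ on $Y$ with
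$$
\int_Wa_g(\xi_j,\d f)=-\int_Y\nu_jf\qquad\text{for all }f\in\cH .
$$

We claim that the $\nu_j$ are linearly independent on each component $Y_0$ of $Y$. Suppose that $\sum t_j\nu_j=0$ on $Y_0$. Near $Y_0$ the section $w=\sum t_jw_j$ is harmonic in $W$ and has vanishing Cauchy data, so its extension by zero is harmonic across $Y_0$. The form $\sum t_j\xi_j$ is locally the derivative of a harmonic function, and $W$ is connected. By the unique continuation theorem \cite{Aronszajn}, this form vanishes on all of $W$. Then $\sum t_j\alpha_j=-\d w$ on $M\setminus\Sigma$. So $\sum t_j\sigma_j=0$, and all $t_j$ vanish.

\textit{Step 2: rearrangement.} For a smooth $\I$-valued density $\nu$ on $Y$, define $\cN\nu\in\cH(V)$ by
$$
\int_V\langle\d\cN\nu,\d f\rangle=\int_Y\nu f\qquad\text{for all }f\in\cH(V).
$$
As $h_j$ is harmonic, $h_j=\cN\mu_j$, where $\mu_j$ is given by its normal derivative. By the definitions of $G$ and $\cN$,
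\begin{equation}\label{eq:dual}
\|\cN\nu\|_{V'}=\sup_F\int_V\langle\d\cN\nu,F\rangle=\sup_F\int_Y\nu\,GF ,
\end{equation}
where $F$ ranges over the unit ball of $L^2(V')$, extended by zero. Each $GF$ is harmonic on $V\setminus V'$ with vanishing normal derivative on $Y$. By elliptic estimates, the sections $GF|_Y$ form a bounded set in $C^1(Y)$, and hence a precompact set in $C^0(Y)$.

Let $\delta$ be the smallest of the constants $\delta_0$ that Lemma \ref{lem:rearrange} gives on the components of $Y$. The $L^1$ norm of $\psi_*\nu_j-\delta\mu_j$ is bounded independently of $\psi$. So we can apply the lemma to a sufficiently fine finite net in our precompact set. By \eqref{eq:dual}, we obtain $\psi$ with
\begin{equation}\label{eq:close}
\|\cN(\psi_*\nu_j)-\delta h_j\|_{V'}\le\delta\eta/2\qquad\text{for all }j .
\end{equation}

Extend the isotopy to an isotopy of $M$ that preserves $V$ and is supported in a collar of $Y$ inside $U\setminus\Sigma$. Let $\Psi$ be its final map. Put $g_1=\Psi_*g$, $\xi_j'=\Psi_*\xi_j$ and $\nu_j'=\psi_*\nu_j$. Then $g_1=g$ outside $U$. By the homotopy formula we still have $\xi_j'\in\alpha_j+\d\cH$. This form vanishes on $V$, and $\int_Wa_{g_1}(\xi_j',\d f)=-\int_Y\nu_j'f$ for all $f\in\cH$.

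\textit{Step 3: a poorly conducting exterior.} Let $a_\epsilon$ equal $a_N$ on $V$ and $\epsilon a_{g_1}$ on $W$. Given a bounded linear functional $T$ on $\cH(V)$, define $v_\epsilon\in\cH$ and $v_0\in\cH(V)$ by
$$
\int_Ma_\epsilon(\d v_\epsilon,\d f)=T(f|_V),\qquad\int_V\langle\d v_0,\d f\rangle=T(f),
$$
for all $f$ in $\cH$ and $\cH(V)$ respectively. Extend $v_0$ to $M$ using a fixed bounded extension operator. Then $f=v_\epsilon-v_0$ satisfies
$$
\int_Ma_\epsilon(\d f,\d f)=-\epsilon\int_Wa_{g_1}(\d v_0,\d f)\le C\sqrt\epsilon\,\|T\|\Big(\int_Ma_\epsilon(\d f,\d f)\Big)^{1/2},
$$
with $C$ independent of $\epsilon$. Therefore
\begin{equation}\label{eq:contrast}
\|v_\epsilon-v_0\|_V\le C\sqrt\epsilon\,\|T\| .
\end{equation}

Taking $T(f)=\int_V\langle F,\d f\rangle$ shows that part 3 holds for $a_\epsilon$, with $\eta/2$ in place of $\eta$, when $\epsilon$ is small. Next take $T(f)=\int_Y\nu_j'f$. By Step 2 the form $\xi_j'+\epsilon\,\d v_\epsilon$ satisfies \eqref{eq:weak}, so it equals $\omega_{a_\epsilon}(\sigma_j)$. On $V$ it is $\epsilon\,\d v_\epsilon$, while $v_0=\cN\nu_j'$. By \eqref{eq:close} and \eqref{eq:contrast}, part 2 holds for $a_\epsilon$ with $c=\epsilon\delta$ and with $3\eta/4$ in place of $\eta$, when $\epsilon$ is small. Fix such an $\epsilon$.

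\textit{Step 4: smoothing.} For $0<t<\rho$, let $\chi_t\colon M\to[0,1]$ be smooth, equal to $1$ on $V$ and supported in $V_{4\rho+t}$. The conductivity
$$
a_{\epsilon,t}=\chi_ta_N+(1-\chi_t)\,\epsilon a_{g_1}
$$
is smooth and satisfies part 1. As $t\to0$ it converges to $a_\epsilon$ almost everywhere, with uniform upper and lower bounds. Subtracting the weak equations and testing with the difference of the solutions gives
\begin{align*}
\|\omega_{a_{\epsilon,t}}(\sigma_j)-\omega_{a_\epsilon}(\sigma_j)\|_{L^2}&\le C_\epsilon\|(a_{\epsilon,t}-a_\epsilon)\,\omega_{a_\epsilon}(\sigma_j)\|_{L^2},\\
\|\d G_{a_{\epsilon,t}}F-\d G_{a_\epsilon}F\|_{L^2}&\le C_\epsilon\|(a_{\epsilon,t}-a_\epsilon)\,\d G_{a_\epsilon}F\|_{L^2}.
\end{align*}
Both right-hand sides tend to zero by dominated convergence. The second does so uniformly on the unit ball of $\cF$, because this ball is precompact in $L^2$. So $a=a_{\epsilon,t}$ has all three properties for small $t$.
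\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Take $\eta_0$ and $C_0$ from Proposition \ref{prop:local}. They do not depend on the conductivity outside $V$. Apply Proposition \ref{prop:steer} with $\eta=\min\{\eta_0/2,\,1/(2C_0)\}$.

Since $a=a_N$ on $V$, the sections $u_j^0-h_j$ and $G_aF-GF$ are harmonic on $V'$. Hence
$$
e\longmapsto\big(u_j^0-h_j-(G_a-G)F_j(e)\big)_j
$$
maps the closed ball of radius $\eta_0$ in $\Harm^b$ to itself, with Lipschitz constant at most $\frac12$. Let $e$ be its fixed point, and let $F$, $q$ and $u_j$ be given by Proposition \ref{prop:local}. On $V'$ the fixed point equation says that
$$
u_j=h_j+e_j-GF_j=u_j^0-G_aF_j .
$$

Define
$$
\tilde a=a+a_N(q\,\cdot,\cdot),\qquad\omega_j=c^{-1}\omega_a(\sigma_j)-\d G_aF_j .
$$
Then $\tilde a$ is a smooth conductivity, because $q$ is smooth, symmetric, supported in $S$ and has $|q|\le\frac12$. The form $\omega_j$ lies in $c^{-1}\alpha_j+\d\cH$ and equals $\d u_j$ on $V'$. For every $f\in\cH$,
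$$
\int_M\tilde a(\omega_j,\d f)=-\int_V\langle F_j,\d f\rangle+\int_S\langle q\,\d u_j,\d f\rangle=0 .
$$
So $\omega_{\tilde a}(\sigma_j)=c\,\omega_j$.

Let $g'$ be the metric with conductivity $\epsilon^{-1}\tilde a$. It equals $g$ outside $U$ and $\epsilon^{-2/(n-2)}g_N$ on $V_\rho$. On $V_\rho$ the harmonic representative of $\sigma_j$ is $c\,\d u_j$, where $u_j$ is harmonic and $\Pi u_j=\Pi h_j=P(\sigma_j)$. Lemma \ref{lem:decay} gives the estimate for $v_{\sigma_j}=u_j-\Pi u_j$. The statement for all $\sigma$ follows by linearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For part 1, apply Theorem \ref{thm:expansion} with $K=\frac12$ and $P=0$. All harmonic representatives are then $\O(r^{1/2})$.

For part 2, approximate the given sections by finite sections $B_1,\dots,B_d$ of $E_{3/2}$ that are still pointwise linearly independent. Apply Theorem \ref{thm:expansion} with $K=\frac32$ and
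$$
P(\sigma)=h\Big[\sum_iL_i(\sigma)B_i\Big].
$$
By \eqref{eq:leading}, every harmonic representative has $A=0$, and its $B$-term is a positive constant times $\sum_iL_i(\sigma)B_i$. This section has no zeros if $L(\sigma)\ne0$, and it vanishes identically otherwise.

Finally, a rank two bundle over a circle has a section without zeros, and it is trivial if it is orientable. If $n=3$ and $M$ is orientable, then $N$ and $E_{3/2}$ are orientable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
A non-zero $\Z_2$-harmonic 1-form is square integrable. It is therefore the harmonic representative of its class, and this class is non-zero. If the form is nondegenerate, then $B$ is a section of $E_{3/2}$ without zeros. The converse statements are Theorem \ref{thm:main}, with $d=1$ and $L\ne0$ for the second one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:links}]
In a homology sphere the meridians generate $H_1(M\setminus\Sigma;\Z)$ freely, so $\I$ exists and is unique. Let $\overline M$ be the branched double cover. The involution rotates the normal planes of the branch locus by $\pi$, so it acts trivially on $H^*(\overline M,\hat M)$. Hence $H^1_-(\hat M)=H^1_-(\overline M)$. This is all of $H^1(\overline M;\R)$, since the invariant part is $H^1(M;\R)=0$. The group $H_1(\overline M;\Z)$ is presented by the symmetrized Seifert matrix, whose determinant is, up to sign, the value of the Alexander polynomial at $-1$ (see \cite[Chapter 9]{Lickorish}). So part 1 follows from Corollary \ref{cor:iff}.

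For part 2, form the connected sum away from $\Sigma$ and extend $\I$ trivially over the new summand. A generator of $H^1(S^1\times S^2)$ has a representative supported in this summand. Multiplying it by a parallel section of $\I$ gives a closed $\I$-valued form. It has a non-zero period over a loop on which $\I$ is trivial, so its class is non-zero. Now apply Corollary \ref{cor:iff}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subspace}]
The finite sections of $E_{1/2}$ form an infinite dimensional space. So there is a linear map $\sigma\mapsto A_\sigma$ into this space whose kernel is the given subspace. Apply Theorem \ref{thm:expansion} with $K=\frac12$ and $P(\sigma)=h[A_\sigma]$. By \eqref{eq:leading}, the harmonic representative of $\sigma$ is $c\,\d(r^{1/2}A_\sigma)+\O(r^{1/2})$. This is bounded if and only if $A_\sigma=0$.
\end{proof}

\end{document}
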